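\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{algorithm}{Algorithm}[section]
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bT}{\mathbb{T}}

\begin{document}
\title{Instance Optimality of Adaptive Finite Element Computations for Each Individual Eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we construct an adaptive finite element method for the first $J$ eigenvalues of a second order elliptic operator that is optimal for each of them separately. By marking with accumulated leverage scores of the residual indicators, we obtain meshes on which every one of these eigenvalues, and every associated eigenfunction, is approximated at least as well as on any bisection mesh with $CJ$ times fewer elements. The constant $C$ does not depend on $J$, on multiplicities or on spectral gaps, and no fine initial mesh is needed. In particular, each member of a multiple eigenvalue converges with its own best rate, which can fail for the standard marking for clusters.
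\end{abstract}

\section{Introduction}

Adaptive finite element methods (AFEMs) are a standard tool for elliptic problems with singular or localized solutions. For boundary value problems, optimal convergence rates were established in \cite{BDD,Ste07,CKNS}, and recently for D\"orfler marking with any bulk parameter \cite{DS} and for maximum marking \cite{Li}. Instance optimality is the stronger property that each computed mesh is as good as the best mesh of comparable size. It was proved in \cite{DKS} for linear elements and the Poisson problem in the plane. For eigenvalue problems, optimal rates are known for simple eigenvalues \cite{DXZ}, multiple eigenvalues \cite{DHZ} and clusters \cite{Gal,BD,BGGG,WBY}.

The results for multiple eigenvalues and clusters assume that the initial mesh resolves a spectral gap. They also bound the error of each eigenvalue through the approximability of the whole invariant subspace (see, e.g., \cite[Remark 3.6 and Corollary 3.9]{BD}), so that the least regular eigenfunction dictates the rate for all. The same feature appears for several goal functionals in \cite{BBHIP}. However, it is known from Babu\v{s}ka and Osborn \cite{BO} that the discrete eigenvalues approximating one multiple eigenvalue may converge with different rates. As far as we know, it has remained open whether an AFEM can give each of them its own best rate. We answer this question affirmatively, in the form of instance optimality.

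The question arises whenever eigenfunctions of different character have equal or nearly equal eigenvalues, as is common in vibration and electronic structure computations. We consider the model problem
\[
Lu:=-\nabla\cdot(A\nabla u)+cu=\lambda u\quad\mbox{in }\Omega,\qquad u=0\quad\mbox{on }\partial\Omega,
\]
with the piecewise polynomial coefficients $A$ and $c$ specified in Section \ref{sec:pre}.

There are two difficulties. First, the eigenfunctions that are easiest to approximate are unknown elements of the eigenspace, and they are not visible in the sum of the error indicators over a basis. Second, a computation cannot distinguish a multiple eigenvalue from a tight cluster. To deal with the first, we use the leverage scores of the residual indicators, which bound the relative indicators of all linear combinations of the computed eigenfunctions at once (Lemma \ref{lem:lev}). The scores are accumulated over the adaptive steps, and an element is marked when its counter reaches one (Lemma \ref{lem:count}). To deal with the second, we compare two meshes directly through the quadratic form of $L-\mu$, with no separation of the spectrum (Lemma \ref{lem:key} and Theorem \ref{thm:val}).

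Several ingredients come from earlier work. We regard a combination of discrete eigenfunctions as the Galerkin solution of a source problem, as in \cite{DXZ,DHZ}. Matrices of residuals were used in \cite{GO} to estimate the errors of the individual members of a multiple eigenvalue. Leverage scores are a standard notion of statistics and randomized linear algebra \cite{DMMW}. The counters are analysed by a charging argument of the kind used in on-line caching \cite{Young}, and they play a role similar to that of the modified errors in tree approximation \cite{BinevDeVore}. As in \cite{BHP}, large elements are refined in order to dispense with a fine initial mesh.

Our main results are the following. Let $\cT_\ell$ be the meshes produced by Algorithm \ref{alg}, and let $\lambda_j(\cT)$ be the $j$-th discrete eigenvalue on a mesh $\cT$.
\begin{itemize}
\item For all $j\le J$ and all bisection meshes $\cT_*$, there holds (see Theorem \ref{thm:main})
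\[
\lambda_j\le\lambda_j(\cT_\ell)\le\lambda_j(\cT_*)\qquad\mbox{whenever}\quad\#\cT_\ell\ge C_*J\,\#\cT_*.
\]
The corresponding statement holds for every eigenfunction of $\lambda_j$. The constant $C_*$ is independent of $j$, $J$, gaps and multiplicities, and no parameter has to be small.
\item There is a double eigenvalue whose lower member is computed by Algorithm \ref{alg} with error $O(N^{-8/3})$, where $N$ is the number of elements, while D\"orfler marking with the summed indicators does not achieve $O(N^{-s})$ for any $s>7/3$ (see Proposition \ref{prop:ex}).
\end{itemize}

Section \ref{sec:pre} collects the notation and the basic estimates. The leverage scores and the algorithm are introduced in Section \ref{sec:afem}. We compare the errors on two meshes in Section \ref{sec:comp} and prove instance optimality in Section \ref{sec:compl}. Examples are given in Section \ref{sec:ex}. We close with remarks on the whole spectrum, on interior eigenvalues and on computational work.

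\section{Preliminaries}\label{sec:pre}

Let $\Omega\subset\mathbb{R}^d$ $(d\ge2)$ be a bounded open polytopic set with Lipschitz boundary, not necessarily connected. Let $\cT_0$ be a conforming simplicial mesh of $\Omega$ that satisfies condition (b) of Section 4 in \cite{Ste08}, and let $\bT$ be the shape regular family of its conforming refinements by bisection. We assume that $A$ is symmetric and uniformly positive definite, that $c\ge0$, and that both are piecewise polynomial over $\cT_0$. The inner product and norm of $L^2(\Omega)$ are $(\cdot,\cdot)$ and $\|\cdot\|_0$, and
\[
a(u,v)=(A\nabla u,\nabla v)+(cu,v),\qquad\|v\|_a^2=a(v,v).
\]
For a fixed degree $p\ge1$, let $V(\cT)\subset H^1_0(\Omega)$ be the Lagrange finite element space over $\cT\in\bT$. We suppose that $V(\cT_0)\ne\{0\}$, and we set $h_T=|T|^{1/d}$, $h(\cT)=\max_{T\in\cT}h_T$ and
\[
D_a(v,\cT)=\inf_{x\in V(\cT)}\|v-x\|_a,\qquad D_0(v,\cT)=\inf_{x\in V(\cT)}\|v-x\|_0 .
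\]
We also fix an arbitrary $\gamma\in(1,2]$ and put $\sigma=(\gamma-1)/(\gamma+1)$. Except in Section \ref{sec:ex}, all constants, including those hidden in $\lesssim$ and $\cong$, depend only on $\cT_0$, $p$, $A$, $c$ and $\gamma$.

Let $\mathbf{REFINE}(\cT,\cM)$ be the coarsest mesh in $\bT$ that refines $\cT$ and in which all elements of $\cM\subset\cT$ are bisected. Let $\cF(\cS)$ be the set of simplices that are bisected in passing from $\cT_0$ to $\cS\in\bT$, so that $\#\cF(\cS)=\#\cS-\#\cT_0$. We use the following facts \cite{BDD,Ste08,CKNS}.
\begin{itemize}
\item The uniform mesh $\cU_g$, which consists of all simplices of generation $g$, belongs to $\bT$.
\item The overlay $\cT\oplus\cS$ of $\cT,\cS\in\bT$ belongs to $\bT$, it has at most $\#\cT+\#\cS$ elements, and $\cT\setminus(\cT\oplus\cS)=\cT\cap\cF(\cS)$.
\item If $\cT_{k+1}=\mathbf{REFINE}(\cT_k,\cM_k)$ for $k\ge0$, then
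\begin{equation}\label{closure}
\#\cT_\ell-\#\cT_0\le C_0\sum_{k<\ell}\#\cM_k .
\end{equation}
\end{itemize}
We write $\cS^{(m)}$ for the mesh obtained from $\cS$ by $m$ calls of $\mathbf{REFINE}$ with all elements marked. Since $\cS$ can be reached from $\cT_0$ by marking elements of $\cF(\cS)$ only, (\ref{closure}) implies
\begin{equation}\label{unif}
\#\cS^{(m)}\le(1+2C_0)^m\,\#\cS .
\end{equation}

\subsection{A boundary value problem}

For $f\in L^2(\Omega)$, let $Kf\in H^1_0(\Omega)$ solve $a(Kf,v)=(f,v)$ for all $v\in H^1_0(\Omega)$. Let $R_\cT$ be the $a$-orthogonal projection onto $V(\cT)$. For $v\in V(\cT)$ and $T\in\cT$, the residual indicator is
\[
\tilde\eta^2(v,f;T)=h_T^2\|f+\nabla\cdot(A\nabla v)-cv\|_{0,T}^2+h_T\|[\![A\nabla v]\!]\cdot\nu\|^2_{0,\partial T\cap\Omega},
\]
where $\nu$ is the unit normal. Here and below, a set of elements in place of $T$ indicates summation. The following results are standard \cite{CKNS,Ver,SZ}.

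\begin{proposition}\label{prop:std}
There are positive constants $C_1,C_2,C_3,c_*$ and $\xi<1$ such that the following statements hold for all $\cT\in\bT$, $f\in L^2(\Omega)$ and $y=Kf$.
\begin{enumerate}
\item[(i)] If $\cT'\in\bT$ refines $\cT$, then
\begin{equation}\label{drel}
\|R_{\cT'}y-R_\cT y\|_a^2\le C_1\tilde\eta^2(R_\cT y,f;\cT\setminus\cT').
\end{equation}
\item[(ii)] The estimator is efficient:
\begin{equation}\label{eff}
\tilde\eta^2(R_\cT y,f;\cT)\le C_2\big(D_a(y,\cT)^2+h(\cT)^2D_0(f,\cT)^2\big).
\end{equation}
\item[(iii)] The quantity $Q(\cT)=D_a(y,\cT)^2+c_*\tilde\eta^2(R_\cT y,f;\cT)$ satisfies $Q(\cT^{(1)})\le\xi Q(\cT)$.
\item[(iv)] For each $v\in H^1_0(\Omega)$, the Scott--Zhang interpolant $x\in V(\cT)$ satisfies
\begin{equation}\label{sz}
\|v-x\|_a+h(\cT)^{-1}\|v-x\|_0\le C_3D_a(v,\cT).
\end{equation}
\end{enumerate}
\end{proposition}

Statement (i) is the localized upper bound of \cite{CKNS}, and (iii) is the contraction theorem of \cite{CKNS} with all elements marked. Statement (ii) is the usual bubble function estimate. Since the coefficients are piecewise polynomial, only $f$ contributes to the oscillation. Applying (iii) $m$ times and then (ii), we obtain

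\begin{corollary}\label{cor:sat}
For each $\varepsilon>0$ there is an integer $m(\varepsilon)$ such that, for all $\cS\in\bT$ and $f\in L^2(\Omega)$,
\begin{equation}\label{sat}
D_a\big(Kf,\cS^{(m(\varepsilon))}\big)\le\varepsilon\big(D_a(Kf,\cS)+h(\cS)D_0(f,\cS)\big).
\end{equation}
\end{corollary}

\subsection{An eigenvalue problem}

Let $0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $L$, repeated according to multiplicity, and let $M(\lambda_j)$ be the eigenspace of $\lambda_j$. Define $L_\cT:V(\cT)\to V(\cT)$ by $(L_\cT w,v)=a(w,v)$ for all $v\in V(\cT)$. Its eigenvalues are $\lambda_1(\cT)\le\lambda_2(\cT)\le\cdots$, with $L^2$-orthonormal eigenfunctions $u_{i,\cT}$. We put $\lambda_i(\cT)=\infty$ for $i>\dim V(\cT)$, and
\[
W_\cT(\Lambda)=\mbox{span}\{u_{i,\cT}:\ i\le\dim V(\cT),\ \lambda_i(\cT)\le\Lambda\}.
\]
By the minimum-maximum principle, $\lambda_i\le\lambda_i(\cT')\le\lambda_i(\cT)$ whenever $\cT'$ refines $\cT$. Comparison with the Laplacian on a cube containing $\Omega$ gives $\lambda_i\gtrsim i^{2/d}$. For $\mu>0$ we set
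\[
B_\mu(u,v)=a(u,v)-\mu(u,v).
\]
We call $\cT\in\bT$ \emph{$j$-fine} if $|T|\le\varepsilon_0/j$ for all $T\in\cT$, where $\varepsilon_0$ is the constant of the next lemma.

\begin{lemma}\label{lem:fine}
There are positive constants $\varepsilon_0$ and $C_4$ such that, for all $j\ge1$ and all $j$-fine meshes $\cT$,
\begin{enumerate}
\item[(i)] $\lambda_j(\cT)\le\Lambda_j:=C_4j^{2/d}$ and $h(\cT)^2\Lambda_j\le1$;
\item[(ii)] $\dim W_\cT(\gamma\lambda_j(\cT))\lesssim j$;
\item[(iii)] if $0<\mu\le\Lambda_j$ and $z\in H^1_0(\Omega)$ is $L^2$-orthogonal to $W_\cT(\gamma\mu)$, then
\begin{equation}\label{coer}
B_\mu(z,z)\ge\sigma\|z\|_a^2,\qquad\mbox{and in particular}\quad\mu\|z\|_0^2\le\|z\|_a^2 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
A $j$-fine mesh refines $\cU_g$ as soon as $\varepsilon_0/j\le2^{-g}\min_{T\in\cT_0}|T|$. Hence any condition of the form ``$\cT$ refines $\cU_g$'' with $2^g\lesssim j$ can be met by decreasing $\varepsilon_0$.

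Since $\dim V(\cU_g)\cong2^g$, the smallest $g$ with $\dim V(\cU_g)\ge j$ satisfies $2^g\lesssim j$. The inverse inequality gives $\lambda_j(\cU_g)\lesssim2^{2g/d}\lesssim j^{2/d}$. This determines $C_4$, and (i) follows for small $\varepsilon_0$. If $\lambda_i(\cT)\le\gamma\lambda_j(\cT)$, then $i^{2/d}\lesssim\lambda_i\le2\Lambda_j$, which proves (ii).

We turn to (iii). Since $\gamma^{-1}<2/(1+\gamma)=1-\sigma$, we can fix $\varepsilon>0$ and $b\ge1$ such that
\[
\gamma^{-1/2}(1+2C_3\varepsilon)+2C_3\varepsilon+b^{-1/2}\le(1-\sigma)^{1/2}.
\]
Write $z=z_1+z_2$, where $z_1$ is the projection of $z$ onto the eigenfunctions of $L$ with eigenvalues at most $b\Lambda_j$. Then
\[
\|z_1\|_a\le\|z\|_a,\qquad\|Lz_1\|_0^2\le b\Lambda_j\|z\|_a^2,\qquad b\mu\|z_2\|_0^2\le\|z\|_a^2.
\]
Let $g$ be minimal with $h(\cU_g)^2b\Lambda_j\le1$, so that $2^g\lesssim j$. For small $\varepsilon_0$, the mesh $\cT$ refines $\cU_{g+m(\varepsilon)}=\cU_g^{(m(\varepsilon))}$. Thus (\ref{sat}) with $f=Lz_1$ gives $D_a(z_1,\cT)\le2\varepsilon\|z\|_a$. By (\ref{sz}) and (i), there is $x\in V(\cT)$ with
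\[
\|z_1-x\|_a+\mu^{1/2}\|z_1-x\|_0\le2C_3\varepsilon\|z\|_a .
\]
Let $P$ be the $L^2$-projection onto $W_\cT(\gamma\mu)$. The function $(I-P)x$ involves only discrete eigenvalues above $\gamma\mu$, so $\|(I-P)x\|_0\le(\gamma\mu)^{-1/2}\|x\|_a$. From $z=(I-P)z$ we get
\[
\mu^{1/2}\|z\|_0\le\gamma^{-1/2}\|x\|_a+\mu^{1/2}\|z_1-x\|_0+\mu^{1/2}\|z_2\|_0\le(1-\sigma)^{1/2}\|z\|_a,
\]
which is (\ref{coer}).
\end{proof}

\section{Adaptive finite element method}\label{sec:afem}

Let $J\ge1$ be the number of eigenvalues to be approximated. On a mesh $\cT$ we work with the space
\[
W_\cT=W_\cT(\gamma\lambda_J(\cT)),\qquad q=q(\cT)=\dim W_\cT\ge1 .
\]
It is determined by the discrete spectrum alone. We do not assume that $\lambda_J<\lambda_{J+1}$.

\subsection{Error indicators and leverage scores}

Each $w=\sum_{i=1}^q\alpha_iu_{i,\cT}\in W_\cT$ is the Galerkin solution of the source problem with load $L_\cT w=\sum_{i=1}^q\alpha_i\lambda_i(\cT)u_{i,\cT}$, that is,
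\begin{equation}\label{source}
w=R_\cT KL_\cT w .
\end{equation}
We define $\eta^2(w;T)=\tilde\eta^2(w,L_\cT w;T)$. For $w=u_{i,\cT}$ this is the usual indicator of the eigenpair. Since $L_\cT w\in V(\cT)$, it follows from (\ref{eff}) that
\begin{equation}\label{eff2}
\eta^2(w;\cT)\le C_2\|KL_\cT w-w\|_a^2 .
\end{equation}
The element and jump residuals are linear in $w$. Hence $\eta^2(w;T)=\alpha^\top G_T\alpha$, where $G_T\in\mathbb{R}^{q\times q}$ is the Gram matrix of the scaled residuals of $u_{1,\cT},\dots,u_{q,\cT}$ on $T$. Let $G=\sum_{T\in\cT}G_T$, with Moore--Penrose inverse $G^+$. The \emph{leverage score} of $T\in\cT$ is
\[
\tau(T)=\mbox{tr}(G^+G_T)\ge0.
\]
The standard indicator for clusters is $\mbox{tr}\,G_T$. The advantage of $\tau$ is the following property.

\begin{lemma}\label{lem:lev}
There holds $\tau(\cT)\le q$, and
\begin{equation}\label{lev}
\eta^2(w;\cM)\le\tau(\cM)\,\eta^2(w;\cT)\qquad\forall w\in W_\cT,\ \forall\cM\subset\cT .
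\end{equation}
\end{lemma}

\begin{proof}
We have $\tau(\cT)=\mbox{tr}(G^+G)=\mbox{rank}\,G\le q$. As $0\le G_T\le G$, the matrix $G_T$ vanishes on the kernel of $G$. On the range of $G$, the positive semidefinite matrix $G^{-1/2}G_TG^{-1/2}$ has trace $\tau(T)$, and hence norm at most $\tau(T)$. Therefore $G_T\le\tau(T)G$, and (\ref{lev}) follows by summation.
\end{proof}

\subsection{Adaptive algorithm}

The algorithm has the usual structure
\[
\mbox{\bf Solve}\rightarrow\mbox{\bf Estimate}\rightarrow\mbox{\bf Mark}\rightarrow\mbox{\bf Refine},
\]
and the discrete problems are assumed to be solved exactly. Each element $T$ carries a counter $\kappa(T)$.

\begin{algorithm}\label{alg}
Choose $J\ge1$ and $\gamma\in(1,2]$.
\begin{enumerate}
\item Set $\kappa(T)=0$ for all $T\in\cT_0$, and let $\ell=0$.
\item Compute the $q_\ell=q(\cT_\ell)$ discrete eigenpairs on $\cT_\ell$ with eigenvalues at most $\gamma\lambda_J(\cT_\ell)$.
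\item Compute the leverage scores $\tau_\ell(T)$ and the priorities
\[
\rho_\ell(T)=\frac{\tau_\ell(T)}{q_\ell}+\frac{|T|}{|\Omega|},\qquad T\in\cT_\ell .
\]
\item Let $\Delta_\ell=1/\max_{T\in\cT_\ell}\rho_\ell(T)$. Add $\Delta_\ell\rho_\ell(T)$ to $\kappa(T)$ for every $T\in\cT_\ell$, and set $\cM_\ell=\{T\in\cT_\ell:\kappa(T)\ge1\}$.
\item Let $\cT_{\ell+1}=\mathbf{REFINE}(\cT_\ell,\cM_\ell)$. New elements get the counter $0$, and the others keep their counters.
\item Increase $\ell$ by one and return to step 2.
\end{enumerate}
\end{algorithm}

An element of largest priority is always marked, so $\#\cT_\ell\to\infty$. By Lemma \ref{lem:lev},
\begin{equation}\label{prio}
\rho_\ell(T)\ge|T|/|\Omega|,\qquad\rho_\ell(\cT_\ell)\le2 .
\end{equation}

\section{Error comparison}\label{sec:comp}

In this section we compare two meshes $\cT,\cS\in\bT$, which need not be nested. Put
\[
\theta=\frac{1}{2C_1C_2},\qquad m=m(\sigma/24),
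\]
with $m(\cdot)$ from Corollary \ref{cor:sat}. The basic hypothesis is that the elements of $\cT$ that are coarser than $\cS^{(m)}$ have little leverage:
\begin{equation}\label{good}
\tau\big(\cT\cap\cF(\cS^{(m)})\big)\le\theta .
\end{equation}
Here $\tau$ is computed on $\cT$. The next lemma is the central estimate of the paper.

\begin{lemma}\label{lem:key}
Let $j\le J$, let $\cT$ and $\cS$ be $j$-fine, and let $0<\mu\le\lambda_j(\cT)$. Suppose that (\ref{good}) holds or that $\cS=\cT$. For $x\in V(\cS)$, let $w$ be the $L^2$-projection of $x$ onto $W_\cT(\gamma\mu)$, and set
\[
z=x-w,\qquad\zeta=\|z\|_a,\qquad\beta=\mu^{-1/2}\|L_\cT w-\mu w\|_0 .
\]
Then
\begin{equation}\label{key}
|B_\mu(w,z)|=|a(w,z)|\le\frac\sigma4(\zeta+\beta)\zeta .
\end{equation}
\end{lemma}

\begin{proof}
Let $f=L_\cT w$. Both $w$ and $f$ belong to $W_\cT(\gamma\mu)\subset W_\cT$, so $(w,z)=(f,z)=0$. This gives the equality in (\ref{key}). If $\cS=\cT$, then $z\in V(\cT)$ and $a(w,z)=(f,z)=0$.

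Now assume (\ref{good}), and let $y=Kf$ and $e=y-w$. Since $a(y,z)=(f,z)=0$, we have $a(w,z)=-a(e,z)$. It therefore suffices to prove that $\|e\|_a\le\frac\sigma4(\zeta+\beta)$.

Let $\cT'=\cT\oplus\cS^{(m)}$. Using (\ref{source}) and Galerkin orthogonality, and then (\ref{drel}), (\ref{lev}), (\ref{good}) and (\ref{eff2}), we get
\begin{align*}
\|e\|_a^2&=\|y-R_{\cT'}y\|_a^2+\|R_{\cT'}y-w\|_a^2\\
&\le D_a(y,\cS^{(m)})^2+C_1\eta^2\big(w;\cT\cap\cF(\cS^{(m)})\big)\\
&\le D_a(y,\cS^{(m)})^2+C_1C_2\theta\|e\|_a^2 .
\end{align*}
Thus $\|e\|_a\le\sqrt2\,D_a(y,\cS^{(m)})$. To estimate the right-hand side, we approximate $y$ by $x$ and $f$ by $\mu x$ in $V(\cS)$. We have $D_a(y,\cS)\le\|e\|_a+\zeta$. Lemma \ref{lem:fine}(i) gives $\mu\le\Lambda_j$ and $h(\cS)\le\mu^{-1/2}$, so that by (\ref{coer})
\[
h(\cS)D_0(f,\cS)\le\mu^{-1/2}\big(\|f-\mu w\|_0+\mu\|z\|_0\big)\le\beta+\zeta .
\]
Hence (\ref{sat}) with $\varepsilon=\sigma/24$ yields
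\[
\|e\|_a\le\sqrt2\,\varepsilon\big(\|e\|_a+2\zeta+\beta\big).
\]
Since $\varepsilon\le1/72$, we conclude that $\|e\|_a\le3\varepsilon(2\zeta+\beta)\le\frac\sigma4(\zeta+\beta)$.
\end{proof}

We first apply this estimate to the eigenvalues.

\begin{theorem}\label{thm:val}
Let $j\le J$, and let $\cT$ and $\cS$ be $j$-fine meshes satisfying (\ref{good}). Then $\lambda_j(\cT)\le\lambda_j(\cS)$.
\end{theorem}

\begin{proof}
Suppose that $\mu:=\lambda_j(\cS)<\lambda_j(\cT)$. By counting dimensions, there is a nonzero $x\in\mbox{span}\{u_{1,\cS},\dots,u_{j,\cS}\}$ that is $L^2$-orthogonal to $u_{1,\cT},\dots,u_{j-1,\cT}$. It satisfies $B_\mu(x,x)\le0$.

Define $w,z,\zeta,\beta$ as in Lemma \ref{lem:key}. Then $w=\sum_i\alpha_iu_{i,\cT}$, where the sum is over the indices $i\ge j$ with $\lambda_i(\cT)\le\gamma\mu$. For these indices $0<\lambda_i(\cT)-\mu\le\mu$. Consequently $\beta=0$ only if $w=0$, and
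\[
B_\mu(w,w)=\sum_i(\lambda_i(\cT)-\mu)\alpha_i^2\ge\mu^{-1}\sum_i(\lambda_i(\cT)-\mu)^2\alpha_i^2=\beta^2 .
\]
Together with (\ref{key}) and (\ref{coer}), this leads to
\[
0\ge B_\mu(w,w)+2B_\mu(w,z)+B_\mu(z,z)\ge\beta^2-\frac\sigma2\beta\zeta+\frac\sigma2\zeta^2 .
\]
The quadratic form on the right is positive definite, because $\sigma^2/4<2\sigma$. Hence $\beta=\zeta=0$ and $x=0$, which is a contradiction.
\end{proof}

For the eigenfunctions we have the following counterpart.

\begin{theorem}\label{thm:fun}
Let $j\le J$, and let $\cT$ and $\cS$ be $j$-fine. Suppose that (\ref{good}) holds or that $\cS=\cT$. Then, with $C_5=(4+8/\sigma)C_3$,
\[
\inf_{w\in W_\cT}\|u-w\|_a\le C_5D_a(u,\cS)\qquad\forall u\in M(\lambda_j).
\]
\end{theorem}

\begin{proof}
Take $\mu=\lambda_j\le\lambda_j(\cT)$ and $D=C_3D_a(u,\cS)$. By (\ref{sz}) and Lemma \ref{lem:fine}(i), there is $x\in V(\cS)$ with $\|u-x\|_a\le D$ and $\mu^{1/2}\|u-x\|_0\le D$. Since $B_\mu(u,\cdot)=0$,
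\begin{equation}\label{resx}
|B_\mu(x,v)|\le D\big(\|v\|_a+\mu^{1/2}\|v\|_0\big)\qquad\forall v\in H^1_0(\Omega).
\end{equation}
Define $w,z,\zeta,\beta$ as in Lemma \ref{lem:key}. We choose $v=z$ in (\ref{resx}) and use (\ref{coer}) and (\ref{key}) to obtain
\[
\sigma\zeta^2\le B_\mu(x,z)-B_\mu(w,z)\le2D\zeta+\frac\sigma4(\zeta+\beta)\zeta .
\]
Therefore
\begin{equation}\label{zeta}
3\sigma\zeta\le8D+\sigma\beta .
\end{equation}
Next we choose $v=L_\cT w-\mu w\in W_\cT(\gamma\mu)$. Then $(z,v)=0$ and $\|v\|_a\le(2\mu)^{1/2}\|v\|_0$, so
\[
\|v\|_0^2=B_\mu(w,v)=B_\mu(x,v)-a(z,v)\le\big((\sqrt2+1)D+\sqrt2\,\zeta\big)\mu^{1/2}\|v\|_0 .
\]
It follows that $\beta\le3D+2\zeta$. Inserting this into (\ref{zeta}), we get $\zeta\le(3+8/\sigma)D$. The assertion follows from $\|u-w\|_a\le D+\zeta$.
\end{proof}

\section{Complexity}\label{sec:compl}

It remains to show that, for a given mesh $\cS$, the algorithm reaches a mesh with the property (\ref{good}) before it has created more than a multiple of $J\,\#\cS$ elements. We measure its progress by
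\[
t_\ell=\sum_{k<\ell}\Delta_k .
\]

\begin{lemma}\label{lem:count}
For every simplex $T$,
\begin{equation}\label{charge}
\sum_{k:\,T\in\cT_k}\Delta_k\rho_k(T)\le2 .
\end{equation}
Moreover, for all $\ell\ge0$,
\begin{equation}\label{time}
\Delta_\ell\le\#\cT_\ell\le\#\cT_0+2C_0t_\ell,\qquad t_\ell\max_{T\in\cT_\ell}|T|\le4|\Omega| .
\end{equation}
\end{lemma}

\begin{proof}
The counter of $T$ grows by at most one in each step, and $T$ is bisected as soon as its counter reaches one. This proves (\ref{charge}).

By (\ref{prio}), $\max_T\rho_\ell(T)\ge1/\#\cT_\ell$, so $\Delta_\ell\le\#\cT_\ell$. A simplex is marked at most once, and only after it has received increments of total size at least one. Hence
\[
\sum_{k<\ell}\#\cM_k\le\sum_{k<\ell}\Delta_k\rho_k(\cT_k)\le2t_\ell,
\]
and the bound for $\#\cT_\ell$ follows from (\ref{closure}).

Finally, let $T\in\cT_\ell$. Each mesh $\cT_k$ with $k<\ell$ contains $T$ or one of its ancestors. If $T'$ is such a simplex, then (\ref{charge}) and (\ref{prio}) give $\sum_{k:\,T'\in\cT_k}\Delta_k\le2|\Omega|/|T'|$. The volumes of these simplices are $|T|,2|T|,4|T|,\dots$, and summation yields $t_\ell\le4|\Omega|/|T|$.
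\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
There is a constant $C_*$, depending only on $\cT_0$, $p$, $A$, $c$ and $\gamma$, with the following property. Let $J\ge1$, and let $\{\cT_\ell\}$ be the meshes produced by Algorithm \ref{alg}. If $1\le j\le J$, if $\cT_*\in\bT$ satisfies $\dim V(\cT_*)\ge j$, and if
\[
\#\cT_\ell\ge C_*J\,\#\cT_*,
\]
then
\begin{equation}\label{main1}
\lambda_j\le\lambda_j(\cT_\ell)\le\lambda_j(\cT_*)
\end{equation}
and
\begin{equation}\label{main2}
\inf_{w\in W_{\cT_\ell}}\|u-w\|_a\le\inf_{v\in V(\cT_*)}\|u-v\|_a\qquad\forall u\in M(\lambda_j).
\end{equation}
\end{theorem}

\begin{proof}
First, we construct a comparison mesh. Let $\cU_g$ be the coarsest $j$-fine uniform mesh. Then $\#\cU_g\lesssim j\le\dim V(\cT_*)\lesssim\#\cT_*$. With $\varepsilon=C_5^{-2}(1+C_3)^{-1}$, set
\[
\cS_0=\cT_*\oplus\cU_g,\qquad\cS=\cS_0^{(m(\varepsilon))},\qquad\cF=\cF(\cS^{(m)}).
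\]
The meshes $\cS_0$ and $\cS$ are $j$-fine refinements of $\cT_*$, and $\#\cF\lesssim\#\cT_*$ by (\ref{unif}). For $u\in M(\lambda_j)$, we apply (\ref{sat}) with $f=\lambda_ju$, and then (\ref{sz}) and $h(\cS_0)^2\lambda_j\le1$, to get
\begin{equation}\label{better}
D_a(u,\cS)\le\varepsilon\big(1+C_3h(\cS_0)^2\lambda_j\big)D_a(u,\cS_0)\le C_5^{-2}D_a(u,\cT_*).
\end{equation}

Next, we bound the initial phase. We have $t_k\to\infty$ by (\ref{time}). Let $k_0\ge1$ be the first index with $t_{k_0}\ge t_*:=4|\Omega|J/\varepsilon_0$. Then (\ref{time}) gives
\[
t_{k_0}\le t_*+\Delta_{k_0-1}\le t_*+\#\cT_0+2C_0t_*\lesssim J .
\]
It also shows that $\cT_k$ is $J$-fine, and hence $j$-fine, for all $k\ge k_0$. By Lemma \ref{lem:fine}(ii), there is a number $\bar q\lesssim J$ such that
\begin{equation}\label{qbar}
\tau_k(T)\le\bar q\,\rho_k(T)\qquad\forall T\in\cT_k,\ \forall k\ge k_0 .
\end{equation}

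We now claim that, if $C_*$ is large enough, there is an index $k$ with
\begin{equation}\label{claim}
k_0\le k<\ell\qquad\mbox{and}\qquad\tau_k(\cT_k\cap\cF)\le\theta .
\end{equation}
Suppose that there is none. Then either $\ell\le k_0$ or, by (\ref{qbar}) and (\ref{charge}),
\[
\theta(t_\ell-t_{k_0})\le\sum_{k=k_0}^{\ell-1}\Delta_k\tau_k(\cT_k\cap\cF)\le\bar q\sum_{T\in\cF}\ \sum_{k:\,T\in\cT_k}\Delta_k\rho_k(T)\le2\bar q\,\#\cF .
\]
In both cases (\ref{time}) yields
\begin{equation}\label{final}
\#\cT_\ell\le\#\cT_0+2C_0\big(t_{k_0}+2\bar q\,\#\cF/\theta\big)\lesssim J+\bar q\,\#\cT_*\lesssim J\,\#\cT_* .
\end{equation}
This is impossible if $C_*$ exceeds the hidden constant, and the claim is proved.

Finally, let $k$ satisfy (\ref{claim}). Then (\ref{good}) holds for $\cT_k$ and $\cS$, and Theorem \ref{thm:val} gives
\[
\lambda_j\le\lambda_j(\cT_\ell)\le\lambda_j(\cT_k)\le\lambda_j(\cS)\le\lambda_j(\cT_*),
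\]
which is (\ref{main1}). For $u\in M(\lambda_j)$, we apply Theorem \ref{thm:fun} to the pair $(\cT_\ell,\cT_\ell)$ and to the pair $(\cT_k,\cS)$:
\[
\inf_{w\in W_{\cT_\ell}}\|u-w\|_a\le C_5D_a(u,\cT_\ell)\le C_5D_a(u,\cT_k)\le C_5^2D_a(u,\cS).
\]
In view of (\ref{better}), this proves (\ref{main2}).
\end{proof}

The mesh $\cT_*$ may be chosen differently for each $j$ and each $u$, while the sequence $\{\cT_\ell\}$ is the same for all of them. In terms of rates, we obtain

\begin{corollary}\label{cor:rate}
Let $j\le J$ and $s>0$. Suppose that, for every real $N\ge N_0$, some $\cT\in\bT$ with $\#\cT\le N$ satisfies $\lambda_j(\cT)-\lambda_j\le EN^{-s}$. Then
\[
\lambda_j(\cT_\ell)-\lambda_j\le E\,(C_*J)^s\,(\#\cT_\ell)^{-s}\qquad\mbox{whenever}\quad\#\cT_\ell\ge C_*JN_0 .
\]
No assumption is made on the other eigenvalues, including those equal to $\lambda_j$.
\end{corollary}

\section{Examples}\label{sec:ex}

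We show that the rates in Corollary \ref{cor:rate} can be strictly better than those available for clusters. In this section $L=-\Delta$, $d=3$ and $N=\#\cT$, and the constants may depend on the eigenfunctions considered.

\begin{lemma}\label{lem:edge}
Let $P$ be a Lipschitz polygon with largest angle $\omega$, where $\alpha=\pi/\omega$ is not an integer, and let $\varphi>0$ be its first Dirichlet eigenfunction. Let $u=\varphi(x_1,x_2)\sin(k\pi x_3/H)$ on $P\times(0,H)$, with an integer $k\ge1$. If $\cT$ divides the vertical edge with angle $\omega$ into $n$ segments, then
\[
D_a(u,\cT)^2\gtrsim n^{-2\alpha}\ge N^{-2\alpha}.
\]
If $p>3\alpha$, then for every large $N'$ there is $\cT\in\bT$ with $\#\cT\le N'$ and $D_a(u,\cT)^2\lesssim(N')^{-2\alpha}$.
\end{lemma}

\begin{proof}
In polar coordinates $(r,\psi)$ at the corner, the Fourier--Bessel series of $\varphi$ begins with a multiple of $r^\alpha\sin\alpha\psi$. This multiple is nonzero because $\varphi>0$. Let $\Gamma$ be a closed segment of the edge on which $\sin(k\pi x_3/H)\ne0$. As $h\to0$, the functions $h^{-\alpha}u(x_0+h\,\cdot)$ converge in $H^1$ on bounded subsets of the wedge, uniformly in $x_0\in\Gamma$, to multiples of $r^\alpha\sin\alpha\psi$ with factors bounded away from zero.

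Neither this limit nor $u$ is a polynomial on any open set. The shape regular simplices of unit volume that contain the origin form a compact family, and only finitely many elements exceed any given size. Hence every element $T$ that meets $\Gamma$ satisfies
\[
\inf_{\deg v\le p}\|\nabla(u-v)\|_{0,T}^2\gtrsim h_T^{2\alpha+1}.
\]
The mesh segments that cover $\Gamma$ belong to distinct elements, and their lengths $l_i$ satisfy $\sum_il_i\ge|\Gamma|$. By H\"older's inequality, $D_a(u,\cT)^2\gtrsim\sum_il_i^{2\alpha+1}\gtrsim n^{-2\alpha}$.

For the upper bound, let $r$ denote the distance to the vertical edges, and let $r_T=\min_Tr$. The Fourier--Bessel series at the corners and reflection across the sides give $|\nabla^iu|\lesssim r^{\alpha-i}$ for $1\le i\le p+1$. The squared energy error of the Scott--Zhang interpolant on $T$ is therefore at most a multiple of
\[
E_T=h_T^{2p+3}(h_T+r_T)^{2\alpha-2p-2}.
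\]
Given a small $\delta>0$, refine until $E_T\le\delta$ for all $T$, marking the elements that violate this. A marked element of size $h$ satisfies $h\ge\delta^{1/(2\alpha+1)}$ and $h+r_T\le R_h:=(h^{2p+3}/\delta)^{1/(2p+2-2\alpha)}$. Each generation thus contains $O(R_h^2h^{-3})$ marked elements. For $p>3\alpha$ the power of $h$ in this expression is negative, so the sum over the generations is dominated by the smallest $h$. By (\ref{closure}), the final mesh has $N\lesssim\delta^{-1/(2\alpha+1)}$ elements, and $D_a(u,\cT)^2\lesssim N\delta\lesssim\delta^{2\alpha/(2\alpha+1)}$.
\end{proof}

{\bf Example 1} Let $P=(-1,1)^2\setminus[0,1)^2$, with first eigenpair $(\lambda_P,\varphi)$. We have $\lambda_P<2\pi^2$, since $P$ strictly contains a unit square. Let $\Omega=P\times(0,H)$ with $H^2=3\pi^2/(2\pi^2-\lambda_P)$. Then
\[
u=\sin(\pi x_1)\sin(\pi x_2)\sin(\pi x_3/H)\qquad\mbox{and}\qquad u'=\varphi(x_1,x_2)\sin(2\pi x_3/H)
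\]
belong to the same eigenvalue $\lambda$. Let $j$ be the smallest index with $\lambda_j=\lambda$. By \cite{BO}, on fine meshes $\lambda_j(\cT)-\lambda$ is bounded by a multiple of $D_a(v,\cT)^2$ for any normalized $v\in M(\lambda)$. Taking for $v$ a multiple of the smooth function $u$ and using uniform meshes, we obtain from Corollary \ref{cor:rate} that, for $J\ge j$,
\[
\lambda_j(\cT_\ell)-\lambda\lesssim(\#\cT_\ell)^{-2p/3}.
\]
On the other hand, $D_a(u',\cT)^2\gtrsim N^{-4/3}$ on every mesh by Lemma \ref{lem:edge}. The bounds of \cite{DHZ,Gal,BD}, which involve the whole eigenspace, can therefore give at most the order $N^{-4/3}$, whatever the degree $p$.

\medskip
{\bf Example 2} The loss occurs in the standard algorithm itself, and not only in its analysis. Let $\Omega=\Omega_1\cup\Omega_2$ consist of two prisms with disjoint closures, where $\Omega_1$ has a regular octagon as its base ($\alpha=4/3$) and $\Omega_2$ has an L-shaped base ($\alpha=2/3$). Scale them so that their first eigenvalues agree. Then $\lambda_1=\lambda_2<\lambda_3$.

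\begin{proposition}\label{prop:ex}
In Example 2, let $p\ge5$ and let $\cT_0$ be sufficiently fine.
\begin{enumerate}
\item[(i)] Algorithm \ref{alg} gives $\lambda_1(\cT)-\lambda_1\lesssim N^{-8/3}$.
\item[(ii)] Uniform refinement gives $\lambda_1(\cT)-\lambda_1\gtrsim N^{-8/9}$.
\item[(iii)] Let $\vartheta\in(0,1)$. Suppose that in each step we mark a minimal set of elements with the largest indicators $\eta_T^2=\eta^2(u_{1,\cT};T)+\eta^2(u_{2,\cT};T)$ whose sum is at least $\vartheta\sum_T\eta_T^2$. Then $\lambda_1(\cT)-\lambda_1$ is not $O(N^{-s})$ for any $s>7/3$.
\end{enumerate}
\end{proposition}

\begin{proof}
The problem decouples. Let $u_i$ be the first eigenfunction on $\Omega_i$, and let $e_i$ be the error of the first discrete eigenvalue on $\Omega_i$. For fine $\cT_0$, these are the two lowest discrete eigenvalues on $\Omega$, and $\lambda_1(\cT)-\lambda_1=\min(e_1,e_2)$. The a priori and a posteriori estimates for simple eigenvalues \cite{BO,DXZ}, which are free of oscillation by (\ref{eff2}), give
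\[
e_i\cong D_a(u_i,\cT)^2\cong\sum_{T\subset\Omega_i}\eta_T^2 .
\]
Now (i) follows from Lemma \ref{lem:edge} and Corollary \ref{cor:rate}, and (ii) follows from Lemma \ref{lem:edge} with $n\cong N^{1/3}$.

We prove (iii). By Lemma \ref{lem:edge}, $\sum_T\eta_T^2\gtrsim e_2\gtrsim N^{-4/3}$. By minimality, the smallest marked indicator and the unmarked ones sum to more than $(1-\vartheta)\sum_T\eta_T^2$. Hence every marked element satisfies $\eta_T^2\gtrsim N^{-7/3}$. If $\min(e_1,e_2)=O(N^{-s})$ with $s>7/3$, then $e_1=O(N^{-s})$, and all indicators in $\Omega_1$ are $O(N^{-s})$. Thus no element of $\Omega_1$ is marked after finitely many steps, and $e_1$ is eventually a positive constant. This is a contradiction.
\end{proof}

\section{Concluding remarks}

We have shown that one adaptive mesh sequence can be instance optimal for each of the first $J$ eigenvalues and for each of their eigenfunctions. The proof also covers the following two variants.

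\subsection{The whole spectrum}

The input $J$ can be removed. Let $\tau_\ell^{[r]}$ and $q_\ell^{[r]}$ be the leverage scores and the dimension on $\cT_\ell$ that correspond to $J=2^r$. In Algorithm \ref{alg}, compute the eigenpairs needed for these quantities and use the priorities
\begin{equation}\label{all}
\rho_\ell(T)=\frac{|T|}{|\Omega|}+\sum_{r\ge0:\ 2^r\le\dim V(\cT_\ell)}\frac{\tau^{[r]}_\ell(T)}{2(r+1)^2q^{[r]}_\ell}.
\end{equation}

\begin{theorem}
There is a constant $C$ such that the meshes produced with (\ref{all}) satisfy, for every $j\ge1$ and every $\cT_*\in\bT$,
\[
\lambda_j(\cT_\ell)\le\lambda_j(\cT_*)\qquad\mbox{whenever}\quad\#\cT_\ell\ge Cj(1+\log j)^2\,\#\cT_* .
\]
\end{theorem}

\begin{proof}
We may assume that $\dim V(\cT_*)\ge j$, since otherwise $\lambda_j(\cT_*)=\infty$. As $1+\pi^2/12<2$, the priorities satisfy (\ref{prio}), so Lemma \ref{lem:count} remains valid. Take $J=2^r$ with $j\le J<2j$. On $J$-fine meshes the term with index $r$ is present in (\ref{all}). Hence (\ref{qbar}) holds for $\tau_k^{[r]}$ with $\bar q\lesssim(r+1)^2J$. The proof of Theorem \ref{thm:main} now applies, with the bound $J+\bar q\,\#\cT_*$ in (\ref{final}).
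\end{proof}

\subsection{Interior eigenvalues}

In the proof of Theorem \ref{thm:val}, the inequality (\ref{lev}) is used only for a function $w$ composed of discrete eigenfunctions with indices $i\ge j$. If only $\lambda_{J_0},\dots,\lambda_J$ are wanted, the eigenpairs with indices below $J_0$ may therefore be discarded in Algorithm \ref{alg}. The first term of the priority is omitted when no eigenpair remains. Let $\bar q$ be the largest number of eigenpairs retained in any step. Then (\ref{final}) shows that (\ref{main1}) holds for $J_0\le j\le J$ as soon as $\#\cT_\ell\ge C(\bar q\,\#\cT_*+J)$.

\subsection{Computational work}

Once the eigenpairs are known, the leverage scores on $\cT$ cost $O(q^2\,\#\cT+q^3)$ operations. Our results concern the number of elements and assume exact discrete eigenpairs. We have no bound on the number of adaptive steps other than the number of elements, and we do not claim optimal total work. We also do not know whether the factor $J$ in Theorem \ref{thm:main} can be reduced.

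\end{document}
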